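\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{problem}[subsection]{Problem}
\newtheorem{remark}[subsection]{Remark}
\newcommand\cA{\mathcal{A}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cK{\mathcal{K}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cU{\mathcal{U}}
\newcommand\cV{\mathcal{V}}
\newcommand\cW{\mathcal{W}}
\newcommand\cX{\mathcal{X}}
\newcommand\ocM{\overline{\mathcal{M}}}
\newcommand\fB{\mathfrak{B}}
\newcommand\fC{\mathfrak{C}}
\newcommand\fM{\mathfrak{M}}
\newcommand\fP{\mathfrak{P}}
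\newcommand\fa{\mathfrak{a}}
\newcommand\bA{\mathbb{A}}
\newcommand\CC{\mathbb{C}}
\newcommand\GG{\mathbb{G}}
\newcommand\NN{\mathbb{N}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\uX{\underline{X}}
\newcommand\wt{\widetilde}
\newcommand\virt{{\operatorname{virt}}}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\spe}{sp}

\begin{document}

\title{Stable maps to log singular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Gromov--Witten theory in all genera for singular projective schemes equipped only with local smoothings. This includes the log singular fibers of simple toric degenerations whose local models have smooth general fiber. The theory is a cohomological field theory on the cohomology of nearby cycles. It is computed by log resolutions, and by a global smoothing when there is one.
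\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Logarithmic Gromov--Witten theory, built by Gross and Siebert \cite{GS}, Chen \cite{Chen}, and Abramovich and Chen \cite{AC}, counts curves on a smooth variety using only the special fiber of a degeneration. It requires that fiber to be log smooth. The toric degenerations of mirror symmetry \cite{GSII} fail this requirement. They contain points of the form $xy=tw$, where the log structure is not even coherent. The degeneration of a quartic surface to four planes has $24$ such points.

In 2011 Abramovich and Chen reported that an extension to relatively coherent log structures, which allow such points, was under way \cite[\S1]{AC}. To our knowledge none has appeared. Corti, Graefnitz and Ruddat \cite[\S1]{CGR} raised the problem again in 2025. They ask how to compute the Gromov--Witten theory of a smoothing from the singular log scheme, and they suggest looking for a distinguished class of log resolutions. If a smoothing is given, one can resolve its total space and apply the log smooth theory. This does not show that the answer is determined by the special fiber, and it gives nothing when no smoothing exists.

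We show that log smoothness is not needed. It suffices that the target be covered by open sets with smoothings which are isomorphic on overlaps, with {\em no cocycle condition}. Such data are the starting point of logarithmic deformation theory \cite{GSII,FFR,Felten}, and Chan, Leung and Ma \cite{CLM} build the B-model of a degenerate Calabi--Yau variety from data of this kind. Theorem \ref{Th:main} builds the A-model. It gives a deformation invariant virtual class in every genus, and a cohomological field theory which admits vanishing cycles as insertions. It also gives a class of log resolutions, all of which compute the virtual class. In particular the birational invariance of Abramovich and Wise \cite{AW} has an analogue for modifications of the special fiber which are not toroidal.

The obstructions to gluing local smoothings lie in $H^2$ of a coherent sheaf, and a curve has no $H^2$. Given a family of curves $C$ over an affine base, we replace $X\times C$ by an affine bundle $J$ over it. We choose $J$ affine over $C$, and so positive along the curves that the space of sections changes only by an affine bundle. On $J$ the local smoothings do glue, uniquely up to homotopy. The sections of the glued smoothing have an ordinary virtual class on the generic fiber, and we specialize it.

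The construction combines Jouanolou's device \cite{Jouanolou} with an algebraic form of the domain-dependent perturbations of Ruan and Tian \cite{RT}. Working with spaces of sections follows \cite{AC}. Porta and Yu \cite{PY} construct invariants of smooth rigid spaces, where a global generic fiber is given. For normal crossings there is a symplectic substitute for a missing smoothing \cite{TMZ}.

Our class lives on the stack of ordinary stable maps, or on the stack of \cite{AC} when there is a horizontal boundary. We do not form a stack of log maps to an incoherent log structure. We do not treat local models with orbifold general fiber, and our resolutions need not be crepant, so the main conjecture of \cite{CGR} is not addressed.

Schemes are separated and of finite type over $\CC$ unless indicated otherwise. We put $R=\CC[[t]]$. Formal schemes are $t$-adic and topologically of finite type over $R$, so their rings are excellent. Subscripts $0$ and $\eta$ denote special and generic fibers. Log structures are fine and saturated except in \ref{ss:examples}(3), and $\uX$ is the scheme underlying a log scheme $X$. Chow groups have rational coefficients. An {\em affine bundle} is a torsor under a vector bundle.

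\section{Local smoothings and the main theorem}

\subsection{Smoothings}
Let $U\to B$ be a flat morphism from a scheme to a scheme or algebraic stack. A {\em deformation} of $U/B$ is a formal scheme $\cU$, flat over $B\times\Spf R$, with special fiber $U$. Isomorphisms of deformations are the identity on $U$. A deformation of $U$ induces one of every scheme \'etale over $U$.

Locally on $U$, and smooth locally on $B$, embed $\cU$ with ideal $I$ in a formal scheme $\cE$ smooth over $B\times \Spf R$. We call $\cU$ a {\em smoothing} if
\begin{equation}\label{eq:smoothing}
I/I^2\longrightarrow \Omega_{\cE/B\times\Spf R}|_{\cU}
\end{equation}
becomes split injective when $t$ is inverted. This is the Jacobian criterion for the generic fiber to be smooth over $B$. It does not depend on $\cE$.

\begin{definition}
Let $Y\to B$ be flat. A {\em system of local deformations} of $Y/B$ is an \'etale surjection $U\to Y$ with $U$ affine, together with a deformation $\cU$ of $U/B$ whose two pullbacks to $U\times_YU$ are isomorphic. It is a {\em system of local smoothings} if $\cU$ is a smoothing. A deformation of a scheme \'etale over $Y$ is a {\em member} of the system if it is \'etale locally isomorphic to $\cU$. We identify systems with the same members.
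\end{definition}

This is a version without log structures of a notion in \cite{CLM,Felten}. Systems pull back under base change. They also pull back along a smooth morphism $Y'\to Y$, because an affine scheme smooth over $U$ has a smooth lift over $\cU$, unique up to isomorphism. When $B$ is not mentioned it is $\Spec\CC$.

\subsection{Examples}\label{ss:examples}
\begin{enumerate}
\item The special fiber of a flat projective $R$-scheme with smooth generic fiber has a system of local smoothings.
\item So does a vertical log smooth scheme $X$ over the standard log point, by the local existence and uniqueness of log smooth deformations \cite[3.14]{Kato}. We say that $X$ is {\em of Deligne--Faltings type} if there is a sharp toric monoid $Q$ and a map $Q\to\ocM_X$ which locally lifts to a chart, such that the class of $t$ is the image of an element $\rho\ne0$ in the interior of $Q$. Simple normal crossings fibers, with any multiplicities, are of this type with $Q=\NN^r$.
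\item Let $X$ be a positive and simple toric log Calabi--Yau space, or a toroidal crossing space with a simple section. It has \'etale local toric models, also along its log singular locus. By \cite[Theorem 2.11]{GSII} and \cite[\S6]{FFR}, on an affine open set a deformation with these local models lifts from one order to the next, uniquely up to isomorphism of liftings. Thus the log structure determines a system of local deformations. They are smoothings when the toric models have smooth general fiber. This holds for the Calabi--Yau spaces in dimension at most three, and in any dimension when the monodromy simplices are standard \cite[\S2.1]{GSII}. It also holds for a projective normal crossings space with a general section of a globally generated $\mathcal T^1$ \cite[\S6]{FFR}.
\item If $X$ has isolated singularities, any choice of smoothings of small affine neighborhoods of the singular points gives a system.
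\end{enumerate}

Write $\cK_{g,n}(X,\beta)$, or just $\cK(X)$, for the stack of stable maps of class $\beta\in H_2(X,\ZZ)$. It is proper for any projective $X$, but its usual obstruction theory need not be perfect.

\begin{problem}
Does a system of local smoothings determine a Gromov--Witten theory of $X$?
\end{problem}

\begin{theorem}\label{Th:main}
Let $X$ be a projective scheme of pure dimension $d$ with a system of local smoothings. For all $g,n,\beta$ there is a canonical class
\[
[\cK_{g,n}(X,\beta)]^\virt\in A_*(\cK_{g,n}(X,\beta)).
\]
If $X$ is Gorenstein, it has dimension $(d-3)(1-g)+n-\beta\cdot\omega_X$. The classes have the following properties.
\begin{enumerate}
\item If the system comes from a projective smoothing $\cX\to\Spec R$, the class is the specialization of $[\cK(\cX_\eta)]^\virt$, summed over the curve classes which specialize to $\beta$.
\item For a flat projective family $X\to B$ over a smooth curve, with a system of local smoothings over $B$, the classes of the fibers are Gysin restrictions of one class on $\cK(X/B)$.
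\item If $X$ is vertical log smooth of Deligne--Faltings type, the class is the pushforward of the logarithmic virtual class of \cite{AC,GS}.
\item Every $X$ has a log resolution in the sense of \ref{ss:resolution}. For any log resolution, the class is the pushforward of its logarithmic virtual class.
\item The nearby cycles of the local smoothings glue to a complex $\psi_X$. The virtual classes extend to a cohomological field theory with unit on $H^*(X,\psi_X)$, over the Novikov ring of $X$. In case (1) this is the Gromov--Witten theory on $H^*(\cX_{\bar\eta},\QQ_\ell)$.
\end{enumerate}
\end{theorem}

In particular $X$ has an associative big quantum product. Part (5) also has an immediate consequence for smooth varieties.

\begin{corollary}
Let $\cX$ and $\cX'$ be projective smoothings of $X$ whose formal completions are \'etale locally isomorphic as deformations of $X$. There is an isomorphism $H^*(\cX_{\bar\eta},\QQ_\ell)\cong H^*(\cX'_{\bar\eta},\QQ_\ell)$ which identifies the Gromov--Witten classes in all genera, when curve classes are recorded in $H_2(X,\ZZ)$.
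\end{corollary}

\section{The virtual class of a space of sections}\label{sec:sections}

\subsection{The general setup}
Let $T$ be a normal affine scheme and $\pi:C\to T$ a projective family of nodal curves, possibly disconnected. Let $Y\to C$ be flat and quasi-projective, with a system of local smoothings. Write $\Sec(Y)$ for the $T$-scheme of sections of $Y\to C$, which is locally of finite type. Fix a quasi-compact open subset $H\subset\Sec(Y)$. We shall define a class $v(Y)\in A_*(H)$.

If $J$ is affine over $C$, then
\begin{equation}\label{eq:H2}
H^2(J,\cF)=0\quad\text{for every quasi-coherent }\cF,
\end{equation}
since $T$ is affine and $\pi$ is proper with fibers of dimension one.

\begin{lemma}\label{lem:J}
There is a torsor $J\to Y$ under a vector bundle $F$ such that $J$ is affine over $C$ and $H^1(C_\tau,s^*F)=0$ for every point $(\tau,s)$ of $H$. For any such $J$, the map $\Sec(J)\to\Sec(Y)$ is an affine bundle over $H$.
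\end{lemma}

\begin{proof}
By \cite{Jouanolou} there is a torsor $J_1\to Y$ under a vector bundle $F_1$ with $J_1$ affine. By Serre vanishing over $H$, there is a globally generated line bundle $L$ on $C$ with $H^1(C_\tau,s^*F_1\otimes L)=0$ on $H$. Generators of $L$ give a subbundle $\cO_C\to L^{\oplus r}$. Let $J$ be the pushout of $J_1$ along $F_1\to F=F_1\otimes L^{\oplus r}$. Over an affine open subset of $C$ the subbundle splits, so there $J$ is a vector bundle over $J_1$. Hence $J$ is affine over $C$. The lifts of the universal section $s$ over $H$ form a torsor under the vector bundle $\pi_*s^*F$.
\end{proof}

\begin{lemma}\label{lem:glue}
Let $J$ be a scheme satisfying \eqref{eq:H2}, with a system of local deformations over a scheme $B$.
\begin{enumerate}
\item Some deformation $\cJ$ of $J$ is a member of the system.
\item Any two such are the fibers at $0$ and $1$ of a member of the induced system on $J\times\bA^1$ over $B\times\bA^1$.
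\item If $J$ is affine, any two such are isomorphic.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Spf A$ be an affine member. Let $\Theta$ be the image, in the derivations of $A/t$, of the continuous derivations of $A$ over $B\times\Spf R$. It is unchanged by isomorphisms of deformations. By flat base change it commutes with \'etale localization. So it defines a coherent sheaf $\Theta$ on $J$.

Let $G^m$ be the group of automorphisms of $\Spf A$ which are the identity modulo $t^m$, for $m\ge1$. The exponential and logarithm series converge $t$-adically. Thus $G^m$ consists of the maps $\exp(t^m\delta)$ with $\delta$ a derivation, and $G^m/G^{m+1}=\Theta$. Conjugation by isomorphisms of deformations acts trivially on this quotient.

Choose $\cU$ on an affine \'etale cover $U$ and an isomorphism $\phi:p_1^*\cU\to p_2^*\cU$. Suppose that $\phi_{13}^{-1}\phi_{23}\phi_{12}$ lies in $G^m$, as it does for $m=1$. Its class is a \v Cech $2$-cocycle with values in $\Theta$, hence a coboundary. After composing $\phi$ with a suitable element of $G^m$, the same expression lies in $G^{m+1}$. The corrections converge to a descent datum. Modulo each $t^m$ it defines a sheaf of algebras on the \'etale site of $J$, which is a flat thickening of $J$. This proves (1). The same argument one degree lower, using $H^1(J,\Theta)=0$, proves (3).

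For (2), refine $U$ so that the two deformations are given by descent data $\phi$ and $\phi\circ\exp(t\delta)$ on the same $\cU$. Run the preceding procedure on $U\times\bA^1$, starting from $\phi\circ\exp(\lambda t\delta)$, where $\lambda$ is the coordinate. The cocycle condition holds at $\lambda=0,1$, so each obstruction takes values in $\lambda(\lambda-1)\Theta[\lambda]$. By \eqref{eq:H2} the corrections can be taken of the form $\exp(t^m\lambda(\lambda-1)\delta')$. These do not change the two fibers.
\end{proof}

\begin{lemma}\label{lem:lift}
Let $J$ be affine over $C$ and let $\cJ$ be a deformation of $J/C$.
\begin{enumerate}
\item A smooth morphism $J'\to J$, with $J'$ affine over $C$, lifts to a smooth morphism $\cJ'\to\cJ$.
\item There is a closed embedding $\cJ\subset\cE$ over $C$, where $\cE$ is a deformation of the total space of a vector bundle $E$ on $C$ with $H^1(C_\tau,E)=0$ for all $\tau$.
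\end{enumerate}
\end{lemma}

\begin{proof}
The obstructions in (1) lie in $H^2(J',T_{J'/J})=0$.

For (2), embed $J$ in a sum $E$ of sufficiently ample line bundles, with ideal $I$. Suppose the embedding has been extended modulo $t^m$. The ambient scheme lifts to the next order because $H^2(E,T_{E/C})=0$. The obstruction to extending the embedding lies in $H^1(J,T_{E/C}|_J)$. Changing the lift by a class in $H^1(E,T_{E/C})$ changes the obstruction by the restriction of that class. Restriction is surjective because $H^2(E,I\cdot T_{E/C})=0$.
\end{proof}

\subsection{Intersection theory}\label{ss:chow}
A {\em virtual conormal bundle} for a closed embedding $Z\subset P$ is a vector bundle $\cN$ on $Z$ with a surjection onto the conormal sheaf. It embeds the normal cone in $\cN^\vee$ and so defines a bivariant class $c(\cN):A_*(P)\to A_*(Z)$. These classes commute with base change and with one another. They are {\em multiplicative}: if $Z'\subset Z\subset P$, and an exact sequence
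\[
0\to\cN|_{Z'}\to\cN''\to\cN'\to0
\]
of virtual conormal bundles maps to the sequence of conormal sheaves, then $c(\cN'')=c(\cN')c(\cN)$. If the embedding is regular of codimension equal to the rank of $\cN$, then $c(\cN)$ is the usual Gysin map.

See \cite{Manolache}, and see \cite[Chow Homology, ``Higher codimension gysin homomorphisms'']{Stacks} for Noetherian schemes with a dimension function. We use the latter generality for spectra $Z$ of complete $R$-algebras topologically of finite type. Specialization $\spe:A_*(Z_\eta)\to A_*(Z_0)$ extends a class to $Z$ in any way and intersects it with $t=0$. It commutes with bivariant classes defined over $Z$. Both $\spe$ and $c(\cN)$ commute with flat pullback along completions and along smooth morphisms of affine formal schemes, since normal cones do.

\subsection{The class of a smoothing}\label{ss:class}
Take $\cJ\subset\cE$ as in Lemma \ref{lem:lift}, with ideal $I$. Modulo $t^m$, the sections of $\cE$ form a scheme smooth over $T\times\Spec R/t^m$, because $H^1(C_\tau,E)=0$. This scheme is affine, being a thickening of the vector bundle $\pi_*E$. The sections of $\cJ$ form a closed subscheme. Take inverse limits of coordinate rings, and then spectra. We obtain Noetherian affine schemes
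\[
Z\subset P,\qquad Z_0=\Sec(J),\qquad P_0=\Sec(E).
\]
Products of such schemes are understood to be completed. By Grothendieck's existence theorem we identify coherent sheaves on $C_P$ with those on its $t$-adic completion.

For a coherent sheaf $\cF$ on $C_P$ put $\pi_\sharp\cF=R^1\pi_*(\cF\otimes\omega_\pi)$. This functor is right exact and commutes with base change. Duality gives $\Hom(\pi_\sharp\cF,M)=\Hom(\cF,\pi^*M)$. Let $s$ be the universal section of $\cE$. The map $s^*I\to\cO_{C_P}$ is adjoint to a map $\pi_\sharp s^*I\to\cO_P$. Its image is the ideal of $Z$, since a section lies in $\cJ$ exactly when $s^*I$ maps to zero. On $Z$ we obtain a surjection from
\[
\cN:=\pi_\sharp\cQ,\qquad\text{where }\cQ=s^*(I/I^2),
\]
onto the conormal sheaf of $Z\subset P$. It is natural in the embedding.

Suppose $\cJ$ is a smoothing. The completions of the affine open subsets of $C_Z$ form a flat cover of $C_Z$, since every point specializes to $t=0$. So \eqref{eq:smoothing} shows that over $Z_\eta$ the sheaf $\cQ$ is locally free and $\cQ^\vee$ is a quotient of $s^*T_{\cE/C}$. The bundle $s^*T_{\cE/C}$ has no $H^1$ on the fibers over $Z_0$, hence on all fibers by semicontinuity. The same then holds for $\cQ^\vee$. Therefore $\cN=(\pi_*\cQ^\vee)^\vee$ is a virtual conormal bundle for $Z_\eta\subset P_\eta$. Define
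\begin{equation}\label{eq:v}
v(\cJ)=\spe\big(c(\cN)[P_\eta]\big)\in A_*(\Sec(J)).
\end{equation}

For a smooth morphism $p:Y'\to Y$ over $C$, the map $\Sec(Y')\to\Sec(Y)$ has the usual perfect obstruction theory, dual to $R\pi_*s^*T_{Y'/Y}$. We write $p^!$ for its virtual pullback \cite{Manolache}.

\begin{proposition}\label{prop:v}
The class $v(\cJ)$ does not depend on $\cE$.
\begin{enumerate}
\item It commutes with Gysin pullback along a local complete intersection (lci) morphism $T'\to T$ of normal affine schemes.
\item If $\cJ'\to\cJ$ lifts a smooth morphism $p:J'\to J$ of schemes affine over $C$, then $v(\cJ')=p^!v(\cJ)$.
\item Two members of the same system on $J$ give the same class.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cJ'\to\cJ$ be as in (2). Choose embeddings $\cJ\subset\cE$ and $\cJ'\subset\cE'$, and consider
\[
\cJ'\subset\cJ\times_C\cE'\subset\cE\times_C\cE',\qquad
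Z'\subset Z\times_TP'\subset P\times_TP'.
\]
The embedding of $\cJ'$ in $\cJ\times_C\cE'$ is one of smooth $\cJ$-schemes. Its normal bundle $N'$ is the cokernel of $T_{\cJ'/\cJ}\to T_{\cE'/C}$. By the argument of \ref{ss:class}, $\cN'=(\pi_*s^*N')^\vee$ is a virtual conormal bundle for $Z'\subset Z\times_TP'$ on all of $Z'$. The embedding $Z\times_TP'\subset P\times_TP'$ carries the pullback of $\cN$.

On the generic fiber, the conormal sequence of the three formal schemes is a short exact sequence of bundles. Their duals have no $H^1$ along the curves, so the sequence stays exact under $\pi_\sharp s^*$. By multiplicativity, the class of $\cJ'$ computed in $\cE\times_C\cE'$ is
\[
c(\cN'|_{Z'_0})\,\mathrm{pr}^*v(\cJ),
\]
with $v(\cJ)$ computed in $\cE$. The complex $\pi_*E'\to\pi_*s^*N'$ on $Z'_0$ resolves $R\pi_*s^*T_{J'/J}$, so this expression is $p^!v(\cJ)$.

For $\cJ'=\cJ$ this says that $\cE$ and $\cE\times_C\cE'$ give the same class. By symmetry so does $\cE'$. Independence of $\cE$ and (2) follow.

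For (1), factor $T'\to T$ as a regular embedding in $T\times\bA^N$ followed by the projection. The data $Z\subset P$ and $\cN$ commute with base change. Both pullbacks preserve the fundamental class of $P$, which is flat over $T$. Both commute with $c(\cN)$ and with $\spe$.

For (3), Lemma \ref{lem:glue}(2) and part (1) exhibit the two classes as the restrictions to $0$ and $1$ of one class on $\Sec(J)\times\bA^1$.
\end{proof}

\begin{theorem}\label{Th:sections}
There is a unique class $v(Y)\in A_*(H)$ whose pullback to $\Sec(J)|_H$ is the restriction of $v(\cJ)$, for every $J$ as in Lemma \ref{lem:J} and every member $\cJ$ on $J$. It commutes with shrinking $H$ and with lci base change of $T$. If $p:Y'\to Y$ is smooth and quasi-projective, then $v(Y')=p^!v(Y)$.
\end{theorem}

\begin{proof}
A member $\cJ$ exists by Lemma \ref{lem:glue}. Pullback along an affine bundle is an isomorphism on Chow groups. So by Proposition \ref{prop:v}(3), each $J$ defines a class on $H$.

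Given two choices $J$ and $J'$, the product $J\times_YJ'$ is a third. Its projection to $J$ lifts over $\cJ$ by Lemma \ref{lem:lift}. Over $H$ the corresponding virtual pullback is flat pullback along an affine bundle. Proposition \ref{prop:v}(2) shows that $J$ and $J\times_YJ'$ define the same class, and likewise for $J'$.

The assertions on shrinking and base change are now immediate. For the last one, choose $J\to Y$ and $J'\to Y'$ as in Lemma \ref{lem:J}. Then $J\times_YJ'$ is another such bundle over $Y'$, and it is smooth over $J$. Apply Proposition \ref{prop:v}(2) and the functoriality of virtual pullbacks \cite[Theorem 4.8]{Manolache}.
\end{proof}

\begin{lemma}\label{lem:algebraic}
Suppose the system comes from a flat quasi-projective scheme $Y_R\to C\times\Spec R$ which is smooth over $C_\eta$. Then $v(Y)$ is the specialization of the Behrend--Fantechi class \cite{BF} of $\Sec(Y_\eta)$.
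\end{lemma}

\begin{proof}
Carry out Lemma \ref{lem:J} over $R$, for a quasi-compact open subset of $\Sec(Y_R)$ containing $H$. Embed the resulting scheme $J_R$ in a sufficiently positive vector bundle. The construction of \ref{ss:class} applies to this algebraic embedding. There $c(\cN)[P_\eta]$ is the Behrend--Fantechi class of $\Sec(J_\eta)$, computed from the resolution $\pi_*E\to\pi_*\cQ^\vee$ of $R\pi_*s^*T_{J_\eta/C_\eta}$. Over the chosen open subset it is the flat pullback of the class of $\Sec(Y_\eta)$. Completion is flat and does not change the special fiber, so the specialization is \eqref{eq:v}.
\end{proof}

\section{The stacks of stable maps}

\subsection{From affine bases to stacks}\label{ss:stacks}
Let $\fM=\fM_{g,n}$ be the stack of prestable curves, and $\fP^r$ the stack of such curves with $r$ line bundles. Consider a normal stack $\fB$, representable over some $\fP^r$. We assume that it becomes quasi-projective after base change to any quasi-projective scheme over which the curve is projective. A {\em chart} is a smooth morphism $T\to\fB$ from an affine scheme over which the curve is projective.

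\begin{lemma}\label{lem:charts}
Let $S$ be affine. A morphism $S\to\fB$ with $C_S$ projective factors through a chart. Any two factorizations are dominated by a third.
\end{lemma}

\begin{proof}
Let $L_1,\dots,L_r$ be the line bundles on $C_S$. Choose $M_0$ so that $M_0$ and all $M_i=M_0\otimes L_i$ are very ample, with no $H^1$ on fibers. Generating sections embed $C_S$ in $S\times\prod_{i=0}^r\PP^{N_i}$. Consider the Hilbert scheme of pointed nodal curves of the given degrees in this product with all $H^1(\cO_i(1))=0$. It is quasi-projective. It is also open in a vector bundle over an open substack of $\fP^{r+1}$, hence smooth over $\fP^r$. Pull it back to $\fB$, and let $T$ be an affine bundle over the result with affine total space. Since $S$ is affine, it lifts to $T$.

For two charts, $T_1\times_\fB T_2$ is closed in a scheme of isomorphisms between projective curves with line bundles, so it is quasi-projective. Apply Jouanolou's device again.
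\end{proof}

Suppose that a flat family $Y$ with a system of local smoothings is given over the universal curve of $\fB$, quasi-projective over every chart. Let $\cK$ be an open substack of its stack of sections. Assume that $\cK$ is separated and Deligne--Mumford, that the curve over it is projective, and that it is the quotient of a quasi-projective scheme by a linearized action of a linear group. Stacks of stable maps of bounded degree have these properties, and so do stacks finite and representable over them.

Let $S\to\cK$ be smooth with $S$ affine, and factor $S\to\fB$ through a chart $T$. Then $H=\cK\times_\fB T$ is a quasi-compact open subset of $\Sec(Y_T)$. The map $S\to H$ is lci, as both schemes are smooth over $\cK$. Let $v_S\in A_*(S)$ be the Gysin pullback of $v(Y_T)$. By Lemma \ref{lem:charts} and Theorem \ref{Th:sections}, it does not depend on $T$, and it is compatible with pullback in $S$.

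Such a compatible family comes from a unique class $[\cK]^\virt$. Indeed, by the construction of Totaro and Edidin--Graham \cite{EG}, there are vector bundles over $\cK$ with quasi-projective open subschemes whose complements have arbitrarily large codimension. Let $S$ be an affine Jouanolou bundle over one of these. For large codimension $A_*(\cK)=A_*(S)$, which defines the class. Given another $S'$, we may increase the codimension so that $A_*(S')=A_*(S'\times_\cK S)$. Thus the class pulls back to $v_{S'}$. It commutes with lci base change of $\fB$, by Theorem \ref{Th:sections}.

\subsection{The case of a projective scheme}
Taking $\fB=\fM$ and $Y=X\times C$ defines the class of Theorem \ref{Th:main}. Lemma \ref{lem:algebraic} gives part (1).

The rank of $\cN$ is $\chi(E)-\chi(s^*T_{\cJ/C})$. If $X$ is Gorenstein, the dualizing sheaf of $\cJ/C$ is invertible, and on the generic fiber it is $\det\Omega_{\cJ/C}$. Hence the degree of $s^*T_{\cJ/C}$ can be computed on the special fiber, where it is $\deg s^*F-\beta\cdot\omega_X$. Riemann--Roch gives the stated dimension.

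We prove part (2) in a stronger form, needed in Section \ref{sec:blowup}.

\begin{proposition}\label{prop:deformation}
Let $X\to B$ be flat and projective over a smooth curve, with a system of local deformations over $B$. Let $\cK\subset\cK(X/B)$ be open, closed and of finite type. There is a class on $\cK$ whose Gysin restriction to $\cK_b$ is $[\cK_b]^\virt$ for every $b$ at which the system consists of smoothings.
\end{proposition}

\begin{proof}
Take $\fB=\fM\times B$. Choose $S$ as above with $A_*(S)=A_*(\cK)$ and $A_*(S_b)=A_*(\cK_b)$, and then choose $T$, $J$ and $\cJ\subset\cE$. These choices do not use the smoothing condition.

Let $Z^\circ\subset Z_\eta$ be the open set over which $\cQ\to s^*\Omega_{\cE/C}$ is the inclusion of a subbundle. There $\cN$ is a virtual conormal bundle. Extend the resulting class on $Z^\circ$ to a class $\xi$ on $Z$.

By flatness of $\cJ$, the map $\cQ\to s^*\Omega_{\cE/C}$ commutes with restriction to $b$. Being the inclusion of a subbundle can be tested on residue fields. So $Z_{b,\eta}\subset Z^\circ$ for $b$ as in the statement, and $b^!\xi$ restricts on $Z_{b,\eta}$ to $c(\cN)[P_{b,\eta}]$. Intersection with $t=0$ commutes with $b^!$. Hence the intersection of $\xi$ with $t=0$ restricts to $v(\cJ_b)$. Descend it to $H$ and pull it back to $S$.
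\end{proof}

\subsection{The case of Deligne--Faltings pairs}
For a sharp toric monoid $Q$, let $\cA_Q$ be the quotient stack of $\Spec\CC[Q]$ by its torus. Write $\fM_\Gamma(\cA_Q)$ for the stack of prestable log maps with numerical data $\Gamma$, which includes the contact orders. It is log smooth \cite{AW}. Write $\fM(\underline{\cA}_Q)$ for the stack of underlying maps. It is affine over $\fP^r$, where $r$ is the rank of $Q$, being the space of sections of an affine family.

We use the theorem of \cite[\S3]{AC}: if $W$ is projective and strict over $\cA_Q$, then $\cK_\Gamma(W)\to\cK(\underline W)$ is representable and finite.

\begin{lemma}\label{lem:finite}
The morphism $\fM_\Gamma(\cA_Q)\to\fM(\underline{\cA}_Q)$ is representable and finite.
\end{lemma}

\begin{proof}
It suffices to consider a projective family $C$ over an affine $S$, with a map $C\to\underline{\cA}_Q$. This map is given by line bundles $L_q$ and sections $z^q$, multiplicative in $q\in Q$. Choose a projective $W$ containing $C$ as the complement of a Cartier divisor $D$, such that the $L_q$ for a basis of $Q^{gp}$ extend. Let $h:Q\to\NN$ be a homomorphism which is sufficiently large on the generators. Then $z^q$ extends to a section of $L_q(h(q)D)$, so the map extends to $W\to\underline{\cA}_Q$. The fibers of $C\to S$ are stable maps to $W$, and their log lifts are the log lifts of the maps to $\underline{\cA}_Q$. Now apply the theorem just quoted.
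\end{proof}

\begin{corollary}
Let $X$ be a projective Deligne--Faltings pair whose structure map $X\to\cA_{\NN^r}$ is flat and has a system of local smoothings. Then the stack $\cK_\Gamma(X)$ of \cite{AC} has a canonical virtual class. If the system comes from a projective smoothing of the pair, this class is the specialization of the logarithmic virtual class.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:finite} we may take $\fB=\fM_\Gamma(\cA_{\NN^r})$ and $Y=X\times_{\cA_{\NN^r}}C$ in \ref{ss:stacks}. On a log smooth generic fiber, the virtual class is defined by the obstruction theory of sections relative to $\fB$ \cite{AW}. So Lemma \ref{lem:algebraic} applies.
\end{proof}

\subsection{Compatibility with stable logarithmic maps}
We prove Theorem \ref{Th:main}(3). Let $X$, $Q$ and $\rho$ be as in \ref{ss:examples}(2). Put
\[
G=\Hom(Q^{gp}/\ZZ\rho,\GG_m),\qquad
\cA=[\Spec\CC[Q]/G]=\cA_Q\times_{\cA_\NN}\bA^1.
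\]
The function $t=z^\rho$ maps $\cA$ to $\bA^1$. Since $\rho$ is interior, this map is an isomorphism over $\GG_m$. The log structure of $X$ gives a strict smooth map $X\to\cA_0$, and the members of its system are the smooth lifts over $\cA$. Consider the forgetful morphism
\[
\nu:\fM(\cA/\bA^1)\longrightarrow\fM(\underline{\cA}/\bA^1).
\]

We claim that $\nu$ is finite. A contact order at a marking vanishes on $\rho$, hence is zero. So, as in \cite[\S5]{AC}, the source is the fs fiber product of $\fM_0(\cA_Q)$ and $\fM\times\bA^1$ over $\fM_0(\cA_\NN)$, where the subscript denotes zero contact orders. The target is the analogous product without log structures. The claim follows from Lemma \ref{lem:finite} and the finiteness of saturation.

Over $\GG_m$ both sides are $\fM\times\GG_m$. The source is log smooth over $\bA^1$, hence flat. Therefore
\begin{equation}\label{eq:nu}
\nu_*[\fM(\cA/\bA^1)_0]=\spe[\fM_\eta].
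\end{equation}
The stack of stable log maps to $X$ is the base change of $\nu$ along $\cK(\uX)\to\fM(\underline{\cA}_0)$. Its virtual class is the virtual pullback of $[\fM(\cA/\bA^1)_0]$; see \cite{AW} and \cite[\S3]{ACGS}.

Let $\fB$ be the stack of prestable curves with a $G$-torsor. It is affine over $\fP^r$, and smooth over $\fM$ of relative dimension $(g-1)\dim G$. Given a smooth $S\to\cK(\uX)$ with $S$ affine, factor $S\to\fB$ through a chart $T$. This is also a chart of $\fM$. The torsor gives $C\to BG$, and we set
\[
Y=\uX\times C,\qquad Y'=\uX\times_{BG}C,\qquad V=\underline{\cA}\times_{BG}C.
\]
There are smooth maps $p:Y'\to Y$ and $\mu:Y'\to V_0$. The scheme $V$ is affine over $C\times\bA^1$ and gives a global smoothing of $V_0$. The two induced systems on $Y'$ agree, since for a member $\cU$ on $X$ the formal scheme $\cU\times_{BG}C$ is smooth over both $\cU\times C$ and the completion of $V$. By Theorem \ref{Th:sections},
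\begin{equation}\label{eq:two}
p^!v(Y)=v(Y')=\mu^!v(V_0).
\end{equation}

On stable maps, $p$ induces $\cK(\uX)\times_\fB T\to\cK(\uX)\times_\fM T$. This is a morphism of schemes smooth over $\cK(\uX)$, and its relative dimension $(1-g)\dim G$ is the virtual one. So $p^!$ is the ordinary Gysin map, and the left side of \eqref{eq:two} pulls back to $v_S$.

On the right, $\Sec(V)=\fM(\underline{\cA}/\bA^1)\times_\fB T$. Its generic fiber is smooth of dimension $\dim T+(1-g)\dim G$, again the virtual one. By Lemma \ref{lem:algebraic}, $v(V_0)$ is the flat pullback of \eqref{eq:nu}. Virtual pullback commutes with $\nu_*$ \cite[Theorem 4.1]{Manolache}. Hence the right side of \eqref{eq:two} is the flat pullback of the pushforward of the logarithmic virtual class. Restricting to $S$ proves part (3). \qed

\section{Modifications of the special fiber}\label{sec:blowup}

\subsection{Blowing up a system}\label{ss:center}
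Let $X$ be as in Theorem \ref{Th:main}. Take a member $\cU=\Spf A$ on an affine \'etale cover and an isomorphism $\phi:p_1^*\cU\to p_2^*\cU$. Write
\[
\phi_{13}^{-1}\phi_{23}\phi_{12}=\exp(t\delta).
\]
Let $\fa\subset A$ be an ideal containing a power $t^N$. We call $\fa$ a {\em center} if $\phi$ identifies its two pullbacks and $\delta$ preserves its pullback to the triple overlap.

In that case $\exp(t\delta)$ acts trivially on $\bigoplus_m\fa^m/t\fa^m$, so this algebra descends to $X$. Its $\Proj$ is a projective morphism $f:\wt X\to X$ with a relatively ample bundle $\cO(1)$. The formal blowing up of $\fa$ has the same generic fiber as $\cU$, and gives a system of local smoothings of $\wt X$.

\begin{theorem}\label{Th:blowup}
We have
\[
\sum_{\wt\beta}\cK(f)_*[\cK_{g,n}(\wt X,\wt\beta)]^\virt=[\cK_{g,n}(X,\beta)]^\virt,
\]
where $\wt\beta$ runs over the classes with $f_*\wt\beta=\beta$ and $\wt\beta\cdot\cO(1)=0$.
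\end{theorem}

\begin{proof}
We join $X$ to $\wt X$ by a chain of families. By \cite[Th\'eor\`eme 7]{Elkik}, $A$ is the completion of a flat $R$-algebra $A'$ of finite type with smooth generic fiber. The ideal $\fa$ comes from $A'$. Put $\Sigma'=\Spec R[x,y]/(xy-t)$, and blow up the ideal $\fa+(x^N)$ in $\Spec A'\times_R\Sigma'$.

Where $x$ is invertible this is the unit ideal. Where $y$ is invertible it is the ideal generated by $\fa$. So the blowing up is flat over $\Sigma'$ away from the origin. By \cite[Th\'eor\`eme 5.2.2]{RG}, there is a sequence of point blowings up $\Sigma\to\Sigma'$ over the origin such that the strict transform $W\to\Sigma$ is flat.

Let $D\subset\Sigma$ be the divisor $t=0$. It is connected, and its reduced components are copies of $\bA^1$ or $\PP^1$. Since $A'\to A$ is flat, the completion of $W$ along $t=0$ depends only on $(A,\fa)$ and $\Sigma$, and $\phi$ lifts to it. The automorphism $\exp(t\delta)$ is trivial on the Rees algebra of $\fa+(x^N)$ modulo $t$. Hence $W|_D$ descends to a scheme $X_D$, flat over $D$ and projective over $X\times D$, with a bundle $\cO(1)$.

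Let $\gamma:\Spf\CC[[z]]\to\Sigma$ be an arc centered at $b\in D$ and not contained in $D$. Pulling back $W$ gives a system of local deformations of $X_b$ with parameter $z$. They are smoothings, because nothing was blown up over $t\neq0$. Take the virtual class of stable maps to $X_b$ which have class $\beta$ in $X$ and degree zero on $\cO(1)$. These maps have bounded degree. Let $u(\gamma)\in A_*(\cK_{g,n}(X,\beta))$ be its pushforward. The arcs $(x,y)=(z,1)$ and $(x,y)=(1,z)$ give the two sides of the theorem. It remains to show that $u(\gamma)$ does not depend on $\gamma$.

By connectedness it suffices to compare two arcs centered at distinct points of one component of $D$. Choose an open set $B\cong\bA^1$ of that component containing both points. Along $D$, the completion of $\Sigma$ is that of a smooth surface, whose jet schemes form a tower of affine bundles. So there is a family of arcs $\Spf\cO(B)[[z]]\to\Sigma$, centered along $B$, which contains the two given arcs. It gives a system of local deformations of $X_B/B$. Push the class of Proposition \ref{prop:deformation} forward to $\cK_{g,n}(X,\beta)\times\bA^1$. Its restrictions to all fibers agree, and two of them are the values of $u$ in question.
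\end{proof}

\subsection{Log resolutions}\label{ss:resolution}
Keep $\cU$, $\phi$ and $\delta$. Consider a sequence of formal blowings up $\wt\cU\to\dots\to\cU$, along ideals which contain a power of $t$ and are respected by $\phi$ and $\delta$. At each step $\phi$ and $\delta$ lift, so \ref{ss:center} gives a sequence $\wt X\to\dots\to X$.

Suppose that $\wt\cU$, with the divisorial log structure of $t=0$, is log smooth over $R$. The derivation $\delta$ kills $t$, so in characteristic zero it preserves each component of $t=0$. Thus $\exp(t\delta)$ multiplies each section of the log structure by a unit congruent to $1$ modulo $t$. The log structure therefore descends to $\wt X$, which becomes vertical and log smooth over the standard log point. We call $\wt X$ a {\em log resolution} if it is moreover of Deligne--Faltings type.

\begin{proof}[Proof of Theorem \ref{Th:main}(4)]
Let $\wt X$ be a log resolution. The ideal blown up at each step becomes monomial and invertible on $\wt\cU$. So the corresponding bundle $\cO(1)$ on $\wt X$ is associated with a section of $\ocM_{\wt X}^{gp}$. Its degree on a stable log map is zero, because all contact orders at the markings vanish. The formula now follows from part (3) and repeated use of Theorem \ref{Th:blowup}.

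For existence we use Temkin's theorem \cite{Temkin}; see also \cite[\S2.2]{AT}. To a reduced quasi-excellent Noetherian $\QQ$-scheme with a nowhere dense closed subscheme, it assigns a sequence of blowings up, compatibly with surjective regular morphisms. The centers lie over the subscheme and the singular locus. The final scheme is regular, and the preimage of the subscheme has simple normal crossings support.

By Lemma \ref{lem:glue}(1) and (3), we may take $U\to X$ to be a Zariski cover. Apply the theorem to $\Spec A$ and $t=0$. The centers lie over $t=0$, and functoriality shows that $\phi$ respects them. Let $A_3$ be the ring of the triple overlap. The inclusion $A_3\to A_3[[\epsilon]]$ and its composite with $\exp(\epsilon\delta)$ are regular, faithfully flat, and fix $t$. So they pull the sequence back to the same sequence. Reducing modulo $\epsilon^2$ shows, one step at a time, that $\delta$ preserves the centers.

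We obtain a log smooth $\wt X$. Its reduced components are smooth because the cover is Zariski. So it is of Deligne--Faltings type, with $Q=\NN^r$ and $\rho$ the vector of multiplicities.
\end{proof}

\begin{remark}
The decomposition formula of \cite{ACGS} applies to the resolution just constructed. It writes $[\cK(X)]^\virt$ as a sum over rigid tropical curves.

Smaller resolutions can also be used. Suppose $X$ has two smooth components, with local models $xy=t$ and $xy=tw$. The ideal of either component is a center, and blowing it up gives a log resolution. The two resolutions differ by a flop. Their logarithmic virtual classes have the same image in $\cK(X)$, whether or not $X$ is smoothable.
\end{remark}

\section{Nearby cycles and the cohomological field theory}

We prove Theorem \ref{Th:main}(5). From now on $T$ is smooth. Sheaf operations are performed with coefficients $\Lambda=\ZZ/\ell^m$, and on special fibers we pass to the limit and tensor with $\QQ$. We omit Tate twists, and $H_*$ denotes Borel--Moore homology.

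\subsection{The state space}\label{ss:psi}
For the spectrum $Z$ of a complete $R$-algebra, or the corresponding formal scheme, let $\psi_Z$ be the complex of nearby cycles of $\Lambda$ on $Z_0$. It has a cup product and is contravariant in $Z$. By smooth base change and Popescu's theorem, it commutes with pullback along regular morphisms. By excellence, these include completions and smooth morphisms of affine formal schemes.

An affine member $\cU$ of the system on $X$ is algebraizable \cite[Th\'eor\`eme 7]{Elkik}. So by \cite[\S4]{Illusie}, the complex $\psi_\cU[d]$ is perverse, it is self-dual under cup product, and $\psi_{\cU\times\cU}=\psi_\cU\boxtimes\psi_\cU$.

Every automorphism $\exp(t\delta)$ of $\cU$ acts trivially on $\psi_\cU$. Indeed, $\exp(\lambda t\delta)$ acts on $\psi_{\cU\times\bA^1}=\mathrm{pr}^*\psi_\cU$. Since $\mathrm{pr}^*$ is fully faithful, the action does not depend on $\lambda$. The complexes $\psi_\cU$ therefore have canonical descent data. Perverse sheaves satisfy descent, so they glue to a complex $\psi_X$. Put
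\[
\mathbf H=H^*(X,\psi_X).
\]
The units glue to a section $1$ of the lowest cohomology sheaf of $\psi_X$, so $1\in\mathbf H$.

Let $W$ be affine and smooth over $X\times T$, and let $\cW$ be a member of the induced system over $T$. Locally $\cW$ is smooth over some $\cU$, and any two such maps differ by an automorphism of $\cW$ over $R$. So there is a canonical isomorphism $\psi_\cW=\psi_X|_W$. It is compatible with smooth morphisms $\cW'\to\cW$ and with base change of $T$, as can be checked locally.

\subsection{Euler classes}
Let $\cN$ be a virtual conormal bundle of rank $c$ for an embedding $Z\subset P$ of affine Noetherian $\CC$-schemes. On the henselization of $P$ along $Z$, lift $\cN$ to a bundle and lift its structure map to a surjection onto the ideal of $Z$. This is a section of the dual bundle with zero scheme $Z$. Pulling back the Thom class gives
\[
e(\cN)\in H^{2c}_Z(P).
\]
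Linear interpolation shows that the lift does not matter. The class commutes with arbitrary base change. It is multiplicative in the sense of \ref{ss:chow}, because the exact sequence splits and the Thom class of a sum is a product. As a localized top Chern class, it realizes $c(\cN)$ in cohomology.

Return to $Z\subset P$ as in \ref{ss:class}. We view $e=e(\cN)$ as a morphism $\Lambda_{Z_\eta}\to\Lambda_{P_\eta}[2c]$, summed over the components of $Z_\eta$. Since $\psi_P=\Lambda$, taking nearby cycles gives $\psi_Z\to\Lambda_{P_0}[2c]$. For any closed subset $Z_0'\subset Z_0$ we obtain an operation
\[
H^*_{Z'_0}(Z_0,\psi_Z)\longrightarrow H^*_{Z'_0}(P_0)=H_*(Z'_0),\qquad \alpha\mapsto\alpha\cap e.
\]
The class $1\cap e$ is the cycle class of $v(\cJ)$. Indeed, the closure in $P$ of a cycle representing $c(\cN)[P_\eta]$ has a cohomology class with support in $Z$ which restricts to both fibers.

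Suppose that $Z'\subset Z$ is closed and $e'=\theta\cdot e$ with $\theta\in H^*_{Z'_\eta}(Z_\eta)$. Nearby cycles turn $\theta$ into a class $\psi(\theta)\in H^*_{Z'_0}(Z_0,\psi_Z)$. By functoriality, for $\alpha\in H^*(Z_0,\psi_Z)$,
\begin{equation}\label{eq:cap}
\alpha|_{Z'}\cap e'=(\alpha\cdot\psi(\theta))\cap e .
\end{equation}
If $\theta$ extends over $Z$, with restriction $\theta_0$ to $Z_0$, then the right side is $\theta_0\cap(\alpha\cap e)$.

\subsection{Insertions}
Take $Y=X\times C$. The fiber of $\cJ$ over the $i$th marking is a formal scheme $\cW_i$ as in \ref{ss:psi}, and evaluation maps $Z$ to it. So classes $\alpha_i\in\mathbf H$ give $\alpha=\prod\mathrm{ev}_i^*\alpha_i\in H^*(Z_0,\psi_Z)$. We replace $v(\cJ)$ by $\alpha\cap e$.

Proposition \ref{prop:v} holds for this class. Part (1) follows from base change for $e$ and the naturality of $\psi$. Part (2), and with it independence of $\cE$, is \eqref{eq:cap} with $\theta=e(\cN')$, which is defined over all of $Z\times_TP'$. Part (3) follows from (1). The passage to $H$ in Theorem \ref{Th:sections} and the descent in \ref{ss:stacks} use only homotopy invariance, Gysin maps and the removal of subsets of large codimension. They apply to Borel--Moore homology, and give canonical classes
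\[
\langle\alpha_1,\dots,\alpha_n\rangle_{g,\beta}\in H_*(\cK_{g,n}(X,\beta)).
\]
For $2g-2+n>0$, let $\Omega_{g,n,\beta}(\alpha_1,\dots,\alpha_n)\in H^*(\ocM_{g,n})$ be the pushforward. It is equivariant for permutations of the markings, with the usual signs.

For a global smoothing $\cX$, proper base change gives $\mathbf H=H^*(\cX_{\bar\eta})$. With the algebraic choices of Lemma \ref{lem:algebraic}, $\alpha\cap e$ is the specialization of the cap product of $\alpha$ with the usual virtual class. Specialization commutes with proper pushforward, so $\Omega$ is the Gromov--Witten theory of $\cX_{\bar\eta}$.

\subsection{The diagonal}
The Euler class of the diagonal of the generic fiber of $\cU$ gives, by nearby cycles, a class in $H^{2d}_U(U\times U,\psi_\cU\boxtimes\psi_\cU)$. If $\Delta$ is the diagonal of $X$, self-duality gives
\[
\Delta^!(\psi_X\boxtimes\psi_X)=R\mathcal Hom(\psi_X,\psi_X)[-2d].
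\]
By perversity this complex has no cohomology below degree $2d$. The local classes are therefore sections of a sheaf, and they glue to
\[
\kappa\in H^{2d}_X(X\times X,\psi_X\boxtimes\psi_X).
\]
We also write $\kappa$ for its image in $\mathbf H\otimes\mathbf H$.

Let $\xi:\fM'\to\fM$ be a gluing morphism, with source $\fM_{g-1,n+2}$ or $\fM_{g_1,n_1+1}\times\fM_{g_2,n_2+1}$. Let $\wt\cK$ be the stack of stable maps of total class $\beta$ from the unglued curves. Then $\cK'=\cK(X)\times_\fM\fM'$ has a closed embedding $\iota:\cK'\to\wt\cK$.

\begin{proposition}\label{prop:split}
We have $\iota_*\xi^!\langle\alpha_1,\dots,\alpha_n\rangle=\langle\alpha_1,\dots,\alpha_n,\kappa\rangle$. For a disconnected curve, the classes on $\wt\cK$ are the external products of those of the two factors.
\end{proposition}

\begin{proof}
For the second assertion, choose $T$, $\cJ$ and $\cE$ separately for the two curves. Then $Z$, $P$ and $e$ are products.

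Since $\kappa$ is supported on the diagonal, the construction of the right side produces a class on $\cK'$ before applying $\iota_*$. We show that this class is $\xi^!\langle\alpha_1,\dots,\alpha_n\rangle$. By base change, the latter is the class defined by the glued curve over $\fM'$. Both can be computed on a chart $T\to\fM'$ over which the glued curve $C$ is projective.

Let $\wt C\to C$ be the unglued curve, with points $x_1,x_2$ over the node $x$. Choose $\cJ\subset\cE$ over $C$, with $J$ positive enough for both curves, and pull them back to $\wt C$. We get $Z\subset P$ and $\wt Z\subset\wt P$, with bundles $\cN$ and $\wt\cN$. Let $\cW$ be the fiber of $\cJ$ over $x$. Then $Z\subset\wt Z$ is the preimage of the diagonal of $\cW\times_T\cW$. Likewise $P\subset\wt P$ is the preimage of the diagonal of the fiber of $\cE$; this embedding is regular.

{\em Step 1.} Work on $Z_\eta$. Let $\cQ_x$, $\Omega_{\cE,x}$ and $\Omega_{\cJ,x}$ be the restrictions to the node of $\cQ$, $s^*\Omega_{\cE/C}$ and $s^*\Omega_{\cJ/C}$. There are exact sequences of bundles
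\[
0\to\cQ_x\to\wt\cN\to\cN\to0,\qquad
0\to\cQ_x\to\Omega_{\cE,x}\to\Omega_{\cJ,x}\to0.
\]
The first is dual to the normalization sequence for $\pi_*\cQ^\vee$. Both middle terms map to the conormal sheaf of $Z$ in $\wt P$. The two maps agree on $\cQ_x$, since each sends an equation $h$ of $\cW$ to $h(s(x_1))-h(s(x_2))$. Hence the pushout $\cV$ of the middle terms along $\cQ_x$ is a virtual conormal bundle for $Z_\eta\subset\wt P_\eta$. It fits in exact sequences
\[
0\to\Omega_{\cE,x}\to\cV\to\cN\to0,\qquad
0\to\wt\cN\to\cV\to\Omega_{\cJ,x}\to0,
\]
which map to the conormal sequences of $Z\subset P\subset\wt P$ and of $Z\subset\wt Z\subset\wt P$.

Let $\theta$ be the Euler class of the diagonal of the generic fiber of $\cW/T$. Compute $\alpha\cap e(\cV)$ from each sequence, using multiplicativity and \eqref{eq:cap}. This gives
\begin{equation}\label{eq:split}
\alpha\cap e(\cN)=(\alpha\cdot\mathrm{ev}^*\psi(\theta))\cap e(\wt\cN)\quad\text{in }H_*(Z_0).
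\end{equation}

{\em Step 2.} The special fiber $W$ of $\cW$ is an affine bundle over $X\times T$, say of rank $a$. Let $u$ be the Euler class of the diagonal $W\subset W\times_{X\times T}W$. We claim that
\[
\psi(\theta)=u\cdot\kappa\quad\text{in }H^{2d+2a}_W(W\times_TW,\psi_X\boxtimes\psi_X).
\]
By relative purity, the complex computing cohomology with support in $W$ is the pullback of $\Delta^!(\psi_X\boxtimes\psi_X)[-2a]$. So $2d+2a$ is its lowest degree, and the claim is \'etale local on $W$. Locally there is a smooth map $\cW\to\cU\times T$. The claim is then multiplicativity for
\[
\cW\subset\cW\times_{\cU\times T}\cW\subset\cW\times_T\cW,
\]
where the first embedding is regular also along $t=0$.

{\em Step 3.} The right side of \eqref{eq:split} is now $u\cap((\alpha\cdot\kappa)\cap e(\wt\cN))$. Over $H=\cK'\times_{\fM'}T$, the scheme $Z_0$ is an affine subbundle of codimension $a$ in $\wt Z_0|_H$. Cap product with $u$ is the Gysin restriction to this subbundle. So the two classes on $H$ are equal.
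\end{proof}

\begin{proposition}\label{prop:unit}
If $\beta\ne0$ or $2g-2+n>0$, then $\langle\alpha_1,\dots,\alpha_n,1\rangle$ is the flat pullback of $\langle\alpha_1,\dots,\alpha_n\rangle$ along $\cK_{g,n+1}(X,\beta)\to\cK_{g,n}(X,\beta)$.
\end{proposition}

\begin{proof}
The universal curve $\fC\to\fM$ is \'etale over $\fM_{g,n+1}$, and $\cK_{g,n+1}=\cK_{g,n}\times_\fM\fC$ \cite{Behrend}. Over a chart $T\to\fC$ there is a contraction $C'\to C$ from the $(n+1)$-pointed curve to the $n$-pointed one. It pushes $\cO_{C'}$ forward to $\cO_C$ universally, with no higher direct image. By base change, the flat pullback is the class computed with $C$.

Pull $\cJ\subset\cE$ back from $C$ to $C'$. The condition of Lemma \ref{lem:J} holds on the open set of stable maps which factor through $C$. Since $\cJ$ and $\cE$ are affine over $C$, the schemes $Z\subset P$ do not change. Neither do $\cN$ and the first $n$ evaluation maps.
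\end{proof}

\begin{proof}[End of the proof of Theorem \ref{Th:main}(5)]
By \cite{Behrend}, stabilization $\fM\to\ocM_{g,n}$ is flat. Moreover $\fM'$ and $\fC$ map properly, with degree one, to the pullbacks along it of the gluing and forgetful morphisms of stable curves. Since $\fM$ is smooth, a cohomological bivariant class over $\fM$ is determined by its value on $[\fM]$. So Propositions \ref{prop:split} and \ref{prop:unit} push forward to the splitting axioms for $\Omega$, with $\kappa$ inserted at the node, and to the forgetful axiom.

Put $(\alpha_1,\alpha_2)=\Omega_{0,3,0}(\alpha_1,\alpha_2,1)$. For $\beta\ne0$, the number $\Omega_{0,3,\beta}(\alpha_1,\alpha_2,1)$ vanishes by Proposition \ref{prop:unit}. It remains to show that the pairing is nondegenerate with inverse $\kappa$.

For constant maps from $C=\PP^1$, we may take $T$ to be a point and $\cJ=\cW\times\PP^1$, where $\cW$ is a member on an affine Jouanolou bundle $W\to X$. Then $Z$ is the spectrum of the ring of $\cW$, and $\cN$ is the actual conormal bundle on $Z_\eta$. So the pairing comes from the cup product duality of $\psi_\cW$. Pullback along $W\to X$ is fully faithful, so this duality descends to $\psi_X$. Since $X$ is proper, Verdier duality shows that the pairing on $\mathbf H$ is nondegenerate.

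Write $\kappa=\sum\kappa'\otimes\kappa''$, and evaluate $\Omega_{0,4,0}(\alpha_1,1,1,\alpha_2)$ by the forgetful axiom and by the splitting axiom. We obtain
\[
(\alpha_1,\alpha_2)=\sum(\alpha_1,\kappa')(\kappa'',\alpha_2).
\]
Hence $\kappa$ is inverse to the pairing, and $\sum_\beta q^\beta\Omega_{g,n,\beta}$ is a cohomological field theory with unit.
\end{proof}

\begin{thebibliography}{ACGS}

\bibitem[AC]{AC} D. Abramovich and Q. Chen, {\em Stable logarithmic maps to Deligne--Faltings pairs II}, Asian J. Math. 18 (2014), 465--488. Section numbers refer to the arXiv version of 2011.

\bibitem[ACGS]{ACGS} D. Abramovich, Q. Chen, M. Gross and B. Siebert, {\em Decomposition of degenerate Gromov--Witten invariants}, Compos. Math. 156 (2020), 2020--2075.

\bibitem[AT]{AT} D. Abramovich and M. Temkin, {\em Functorial factorization of birational maps for qe schemes in characteristic 0}, Algebra Number Theory 13 (2019).

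\bibitem[AW]{AW} D. Abramovich and J. Wise, {\em Birational invariance in logarithmic Gromov--Witten theory}, Compos. Math. 154 (2018), 595--620.

\bibitem[B]{Behrend} K. Behrend, {\em Gromov--Witten invariants in algebraic geometry}, Invent. Math. 127 (1997).

\bibitem[BF]{BF} K. Behrend and B. Fantechi, {\em The intrinsic normal cone}, Invent. Math. 128 (1997).

\bibitem[CLM]{CLM} K. Chan, N. C. Leung and Z. N. Ma, {\em Geometry of the Maurer--Cartan equation near degenerate Calabi--Yau varieties}, arXiv:1902.11174.

\bibitem[C]{Chen} Q. Chen, {\em Stable logarithmic maps to Deligne--Faltings pairs I}, Ann. of Math. 180 (2014).

\bibitem[CGR]{CGR} A. Corti, T. Graefnitz and H. Ruddat, {\em Singular log structures and log crepant log resolutions I}, arXiv:2503.11610.

\bibitem[EG]{EG} D. Edidin and W. Graham, {\em Equivariant intersection theory}, Invent. Math. 131 (1998).

\bibitem[E]{Elkik} R. Elkik, {\em Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. 6 (1973).

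\bibitem[FMZ]{TMZ} M. Farajzadeh Tehrani, M. McLean and A. Zinger, {\em The smoothability of normal crossings symplectic varieties}, arXiv:1410.2573.

\bibitem[F]{Felten} S. Felten, {\em Global logarithmic deformation theory}, Lecture Notes in Math. 2373, Springer.

\bibitem[FFR]{FFR} S. Felten, M. Filip and H. Ruddat, {\em Smoothing toroidal crossing spaces}, Forum Math. Pi 9 (2021).

\bibitem[GS1]{GSII} M. Gross and B. Siebert, {\em Mirror symmetry via logarithmic degeneration data, II}, J. Algebraic Geom. 19 (2010).

\bibitem[GS2]{GS} M. Gross and B. Siebert, {\em Logarithmic Gromov--Witten invariants}, J. Amer. Math. Soc. 26 (2013), 451--510.

\bibitem[I]{Illusie} L. Illusie, {\em Autour du th\'eor\`eme de monodromie locale}, Ast\'erisque 223 (1994).

\bibitem[J]{Jouanolou} J.-P. Jouanolou, {\em Une suite exacte de Mayer--Vietoris en $K$-th\'eorie alg\'ebrique}, in Lecture Notes in Math. 341, Springer, 1973.

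\bibitem[K]{Kato} K. Kato, {\em Logarithmic structures of Fontaine--Illusie}, in Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989, 191--224.

\bibitem[M]{Manolache} C. Manolache, {\em Virtual pull-backs}, J. Algebraic Geom. 21 (2012).

\bibitem[PY]{PY} M. Porta and T. Y. Yu, {\em Non-archimedean Gromov--Witten invariants}, arXiv:2209.13176.

\bibitem[RG]{RG} M. Raynaud and L. Gruson, {\em Crit\`eres de platitude et de projectivit\'e}, Invent. Math. 13 (1971).

\bibitem[RT]{RT} Y. Ruan and G. Tian, {\em A mathematical theory of quantum cohomology}, J. Differential Geom. 42 (1995).

\bibitem[S]{Stacks} The Stacks Project Authors, {\em The Stacks Project}.

\bibitem[T]{Temkin} M. Temkin, {\em Functorial desingularization over $\mathbf Q$: boundaries and the embedded case}, Israel J. Math. 224 (2018).

\end{thebibliography}

\end{document}
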